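\documentclass[12pt, twoside, reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\db}{\bar\partial}
\newcommand{\pv}{\mathrm{p.v.}\!}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[One magnetic Steklov band function]{Recovering a surface and its potentials from one magnetic Steklov band function}
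\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Adding a closed $1$-form to a magnetic potential leaves the magnetic field unchanged, but moves the eigenvalues of the magnetic Dirichlet-to-Neumann map. We prove that any one eigenvalue, known for an arbitrarily small open set of such fluxes, determines the surface, its conformal class, the boundary metric, and the magnetic and electric potentials throughout the interior, up to the natural symmetries. This holds among orientable surfaces with first Betti number at least five and non-hyperelliptic double, for arbitrary smooth potentials. If flat connections of rank four are allowed, the lowest eigenvalue determines the metric and the potentials in the same sense on every orientable bordered surface of negative Euler characteristic, and this condition is sharp. The proof shows that at infinity the Bloch variety of the problem is modelled on theta divisors of nodal curves.
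\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

Steklov eigenvalues are measured on the boundary, and most of what they are known to determine lives on the boundary too. For the magnetic Steklov problem on a surface, Ceki\'c and Siffert \cite{CS24} found the complete asymptotic expansion of the spectrum. It depends only on boundary jets, and it may fail to detect even the number of boundary components. They ask in \cite[\S 1.5]{CS24} whether information about the interior can be recovered. We show that everything can be recovered, up to the symmetries of the problem, once the Aharonov--Bohm fluxes are allowed to vary slightly. A single eigenvalue then suffices.

\medskip

All surfaces $(M,g)$ below are smooth, compact, connected and orientable, with $\partial M\neq\emptyset$. A \emph{triple} $(g,A,q)$ consists of the metric, a smooth purely imaginary $1$-form $A$ and a smooth real function $q$. Put $d_A=d+A$. When $0$ is not a Dirichlet eigenvalue of $d_A^*d_A+q$, the \emph{Dirichlet-to-Neumann map} (DN map) is
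\[
\Lambda_{g,A,q}f=(d_Au)|_{\partial M}(\nu),\qquad\text{where}\quad (d_A^*d_A+q)u=0,\quad u|_{\partial M}=f,
\]
and $\nu$ is the outer unit normal. For a real closed $1$-form $\theta$, write
\[
\sigma_1(g,A,q;\theta)\leq\sigma_2(g,A,q;\theta)\leq\dotsb
\]
for the eigenvalues of $\Lambda_{g,A+i\theta,q}$. They depend only on the class of $\theta$ in $H^1(M;\R)$, which we call the \emph{flux}. Borrowing a term from Floquet theory, we refer to $\theta\mapsto\sigma_k(g,A,q;\theta)$ as a \emph{band function}.

\subsection{Determination by one band function}
Call $(M,g)$ \emph{admissible} if $b_1(M)\geq5$ and its double, a closed Riemann surface of genus $b_1(M)$, is not hyperelliptic. In each topological type with $b_1\geq5$, this excludes only a subset of positive codimension in the moduli space.

\begin{thmx}\label{thma}
For $j=1,2$, let $(g_j,A_j,q_j)$ be a triple on $M_j$, with $(M_j,g_j)$ admissible. Let $T:H^1(M_1;\R)\to H^1(M_2;\R)$ be a linear isomorphism and let $k,l\geq1$. Assume that for all $\theta$ in a non-empty open subset of $H^1(M_1;\R)$ both sides of
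\[
\sigma_k(g_1,A_1,q_1;\theta)=\sigma_l(g_2,A_2,q_2;T\theta)
\]
are defined and equal. Then there are a diffeomorphism $\psi:M_1\to M_2$, smooth maps $c:M_1\to\R_{>0}$ and $G:M_1\to\mathbb S^1$, and a sign, such that $\psi^*T=\pm\mathrm{id}$ and
\begin{equation}\label{eq:equivalence}
\psi^*g_2=cg_1,\qquad c|_{\partial M_1}=1,\qquad \pm\psi^*A_2=A_1+G^{-1}dG,\qquad c\,\psi^*q_2=q_1.
\end{equation}
\end{thmx}

The conclusion is optimal: by \cite[Proposition 2.1]{CS24}, it implies that all band functions agree. The surfaces are not assumed to be homeomorphic, nor $T$ to be integral, so the genus and the number of boundary components are among the things determined. If the $M_j$ are planar domains, then $\log c$ is harmonic and vanishes on the boundary. In that case $\psi$ is a Euclidean isometry, which matches the electric potentials and, up to sign, the magnetic fields.

\subsection{All surfaces of negative Euler characteristic}
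Admissibility can be dropped if the fluxes are matrix-valued. Given a flat unitary connection $\nabla$ on $M\times\C^4$, define the DN map as above with $\nabla+A\cdot\mathrm{Id}$ in place of $d_A$. Let $\sigma_1(g,A,q;\nabla)$ be its lowest eigenvalue.

\begin{thmx}\label{thmb}
Let $\chi(M)<0$, and let $(g_j,A_j,q_j)$, $j=1,2$, be any two triples on $M$. Assume that $\sigma_1(g_1,A_1,q_1;\nabla)=\sigma_1(g_2,A_2,q_2;\nabla)$ for every flat unitary connection $\nabla$ on $M\times\C^4$ for which both are defined. Then \eqref{eq:equivalence} holds with the sign $+$, for a diffeomorphism $\psi$ of $M$ acting trivially on $H^1(M;\R)$.
\end{thmx}

Theorem \ref{thmb} fails on both remaining surfaces. On the disk all flat connections are trivial, and there are non-congruent Steklov isospectral convex planar domains \cite{HST26}. On the annulus flat unitary bundles split into line bundles. For the flat cylinder $\mathbb S^1\times[-1,1]$ with $A=0$ and $q=q(x)>0$, the band functions depend only on the Floquet spectrum of $-\partial_x^2+q$, see \cite[Example 2.2]{CS24}. That spectrum does not determine $q$ up to translation and reflection \cite{MvM75}.

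\subsection{Bloch varieties}
Both results come from a statement about complex fluxes. The \emph{Bloch variety} $\mc B(g,A,q)$ is the set of $(\theta,\sigma)\in H^1(M;\C)\times\C$ for which the Steklov problem with flux $\theta$ and eigenvalue $\sigma$ has a non-zero solution (see \S\ref{ssec:bloch}).

\begin{thmx}\label{thmc}
Let $(M_j,g_j)$ be admissible for $j=1,2$, and identify the spaces $H^1(M_j;\C)$ by a real linear isomorphism $T$. If $\mc B(g_1,A_1,q_1)$ and $\mc B(g_2,A_2,q_2)$ have an irreducible component in common, then the conclusion of Theorem \ref{thma} holds.
\end{thmx}

The closest earlier result is due to Colbois, Provenzano and Savo \cite{CPS25}. On a fixed closed surface with $A=0$ and $q=0$, they recover the area and the conformal class from the lowest eigenvalue of the magnetic Laplacian as a function of the flux. They compute its Hessian at zero flux and apply Torelli's theorem. That computation relies on the ground state being constant, which is no longer the case when unknown potentials are present.

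For the Steklov problem on surfaces, boundary invariants were obtained in \cite{GPPS14,LS21,CS24}. Disks and circular annuli are determined among planar domains \cite{Edw93,JW26}. In dimension at least three, if the boundary is Anosov with simple length spectrum, the spectrum determines the boundary jets of $q$ and $dA$ for a known metric. It therefore determines them everywhere in the analytic category \cite{Flo25,DF26}. Recovery of the conformal class, or of smooth potentials, in the interior of a surface is known when the data is the whole DN map \cite{LU01,GT11}.

\subsection{Proof ideas}
We follow the Bloch variety as $\im\theta\to\infty$ in a direction $\xi$. On the double $X$, the class $\xi$ gives a holomorphic $1$-form $\omega$. The solutions become rapidly oscillating, with a phase that is stationary at the zeros of $\omega$. In the limit they turn into holomorphic sections over the \emph{nodal curve} obtained by gluing each interior zero to its mirror image. So the Bloch variety approaches a slice of the theta divisor of that curve (Proposition \ref{prop:limit}). A convexity argument shows that any one component reaches infinity in enough directions (Lemma \ref{lemma:directions}), and a theorem of Ax shows that its limit determines the whole theta divisor (Proposition \ref{prop:unicity}). The divisor gives the conformal class, its position gives $A$, and its conormal directions give $q$ and the boundary metric.

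Several ideas are borrowed. Holomorphic phases with critical points were introduced for the Calder\'on problem by Bukhgeim \cite{Buk08}, and used with first order systems on surfaces in \cite{GT11}. Controlling components of a Bloch variety from infinity goes back to Kn\"orrer and Trubowitz \cite{KT90} on the flat torus; see \cite{Tai24} for Bloch varieties of other manifolds. Convexity of the complementary components of an amoeba appears in \cite{GKZ94}. Proposition \ref{prop:unicity} is in the spirit of the unicity theorems of Yamanoi and of Corvaja and Noguchi for entire curves, see \cite{CN12}.

\subsection{Perspectives}
We do not know whether Theorem \ref{thma} extends, with scalar fluxes, to all surfaces with $\chi(M)<0$. Our results also make no claim about the spectrum at one fixed flux. It would be interesting to recover an unknown connection of higher rank by the same method.

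\subsection{Organization of the paper}
Section \ref{sec:preliminaries} transfers the problem to the double. Section \ref{sec:theta} contains the algebraic geometry and Section \ref{sec:large} the asymptotic analysis. Theorem \ref{thmc} is proved in \S\ref{ssec:proofC}, and Theorems \ref{thma} and \ref{thmb} are deduced in \S\ref{ssec:proofAB}.

\section{Preliminaries}\label{sec:preliminaries}

Until \S\ref{ssec:proofAB} all surfaces are admissible. We use \cite{ACGH85} for the classical theory of curves.

\subsection{The double}
Orient $M$, and let $X=M\cup\tau M$ be its double, with antiholomorphic involution $\tau$, canonical bundle $K$ and genus $\gamma=b_1(M)$. We identify $\HH_\R:=H^1(M;\R)$ and $\HH:=H^1(M;\C)$ with the real and the complex $\tau$-invariant harmonic $1$-forms on $X$. For $\xi\in\HH_\R$ we write
\[
\xi=\omega+\overline\omega,\qquad \omega\in H^0(X,K),\quad \tau^*\omega=\overline\omega.
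\]
Such $\omega$ will be called \emph{real}; they constitute a real form of $H^0(X,K)$.

The map $\theta\mapsto\theta^{0,1}$ is an isomorphism from $\HH$ onto $H^{0,1}(X)$. Let $L_\theta$ be the trivial line bundle with holomorphic structure $\db+i\theta^{0,1}$. For a harmonic map $G:X\to\mathbb S^1$ define $\theta_G\in\HH$ by $i\theta_G^{0,1}=G^{-1}\db G$. The $\theta_G$ form a lattice $\Gamma$, and $J:=\HH/\Gamma=\Pic^0(X)$.

Solve $d{*}d\kappa=-i\,dA$ on $M$ with $\kappa|_{\partial M}=0$. After adding an exact form to $A$, we have
\begin{equation}\label{eq:gauge}
A=i(*d\kappa+\alpha)=\partial\kappa-\db\kappa+i\alpha,\qquad\alpha\in\HH_\R.
\end{equation}
The odd extension of the real function $\kappa$ belongs to $C^{1,1}(X)$. Thus \eqref{eq:gauge} extends $A$ to a $\tau$-invariant Lipschitz form on $X$. Smooth densities on $M$, such as $\mu:=q\,d\mathrm{vol}_g$, are extended evenly. They become Lipschitz densities on $X$, which we identify with $2$-forms.

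\subsection{The Bloch variety}\label{ssec:bloch}
For $(\theta,\sigma)\in\HH\times\C$ consider the bilinear form
\begin{equation}\label{eq:form}
\int_M(d+A+i\theta)u\wedge*(d-A-i\theta)v+\int_Muv\,\mu-\sigma\int_{\partial M}uv\,ds
\end{equation}
on the Sobolev space $H^1(M)$, where $ds$ is arc length. A \emph{solution} at $(\theta,\sigma)$ is a function $u$ for which \eqref{eq:form} vanishes for all $v$. Let $\mc B(g,A,q)$ be the set of points admitting a non-zero solution. For real $\theta$ at which the DN map is defined, its fibre is the spectrum of $\Lambda_{g,A+i\theta,q}$. The form defines a holomorphic family of Fredholm operators of index zero. Hence $\mc B$ is locally the zero set of a holomorphic function, and by transposition
\begin{equation}\label{eq:transpose}
(\theta,\sigma)\in\mc B(g,A,q)\iff(-\theta,\sigma)\in\mc B(g,-A,q).
\end{equation}
Gauge transformations show that $\mc B$ does not depend on the closed forms chosen to represent $\theta$, and that it is periodic under $2\pi H^1(M;\Z)$.

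Split $d_\theta:=d+A+i\theta=\partial_\theta+\db_\theta$ into types, and let $\delta$ be the measure $ds$ regarded as a current on $X$. The even extension of a solution satisfies $d_\theta{*}d_\theta u=(\mu-2\sigma\delta)u$. Since $d_\theta{*}d_\theta=2i\partial_\theta\db_\theta-i\,dA$, this reads
\begin{equation}\label{eq:main}
\partial_\theta\db_\theta u=W_\sigma u\quad\text{on }X,\qquad W_\sigma:=\tfrac12(dA-i\mu)+i\sigma\delta,
\end{equation}
where $dA-i\mu$ is bounded.

\subsection{Zeros of real forms}\label{ssec:zeros}
Call $\xi\in\HH_\R\setminus0$ \emph{simple} if $\omega$ has only simple zeros, and let $Z$ be the set of these $2\gamma-2$ points. At $x\in Z$ there is a holomorphic coordinate $z=z_x$, centred at $x$ and unique up to sign, with $\omega=z\,dz$. We choose the signs so that
\begin{equation}\label{eq:coordinates}
z_{\tau x}\circ\tau=\epsilon_x\overline{z_x},\qquad \epsilon_x\in\{\pm1\},\qquad\epsilon_x=1\ \text{ if }x\notin\partial M.
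\end{equation}
For a form $\eta$ of type $(1,0)$ or $(0,1)$, we write $\eta(x)$ for the coefficient of $dz_x$ or $d\bar z_x$ at $x$. Decompose
\[
Z=P\sqcup\tau P\sqcup B_+\sqcup B_-,\qquad P:=Z\cap(M\setminus\partial M),\quad B_\pm:=\{x\in Z\cap\partial M\mid\epsilon_x=\pm1\}.
\]
Along $\partial M$, a local primitive of $\xi$ has its minima at $B_+$ and its maxima at $B_-$. These alternate, so $|B_+|=|B_-|$ and
\begin{equation}\label{eq:count}
|P|+|B_+|=\gamma-1.
\end{equation}
We call a simple $\xi$ \emph{generic} if the following conditions hold.
\begin{enumerate}[label=(G\arabic*)]
\item A holomorphic form vanishing at $\gamma-1$ points of $Z$ lies in $\C\omega$.
\item If a holomorphic form $\eta\notin\C\omega$ vanishes at $\gamma-2$ points of $Z$, then the values $\eta(x)^2$ at the other $\gamma$ points are pairwise distinct.
\item No non-zero divisor supported in $Z$ is principal.
\end{enumerate}
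Given a partition $Z=\{x,y\}\sqcup Z'\sqcup Z''$ with $|Z'|=|Z''|=\gamma-2$, there are holomorphic forms $\eta,\eta'\notin\C\omega$ vanishing on $Z'$ and $Z''$, respectively. Under (G1), the residue theorem for $\eta\eta'/\omega$ gives
\begin{equation}\label{eq:two-points}
\eta(x)\eta'(x)=-\eta(y)\eta'(y)\neq0.
\end{equation}

\begin{lemma}\label{lemma:generic}
The generic $\xi$ form a residual subset of $\HH_\R$.
\end{lemma}
\begin{proof}
A proper complex analytic subset of a ball in $H^0(X,K)$ meets the real forms in a nowhere dense set, so we may let $\omega$ be complex. The canonical map is an embedding. By the general position theorem, the zeros are simple and satisfy (G1) on a Zariski open set, over which their monodromy is the full symmetric group \cite[Ch.~III, \S1]{ACGH85}.

Suppose that one of the equalities excluded by (G2) holds on an open set. By monodromy all of them hold. The $\gamma$ residues of $\eta^2/\omega$ are then equal and non-zero, contradicting the residue theorem.

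Finally, let $\sum n_xx$ be a non-zero divisor of degree zero supported in $Z$. Along $\omega+s\eta'$ the zero $x$ moves with velocity $\dot z_x=-\eta'(x)$. So the derivative of the class of the divisor, paired with $\eta\in H^0(X,K)$, is $-\sum n_x\eta(x)\eta'(x)$. Choosing $x,y$ with $n_x\neq n_y$ in \eqref{eq:two-points} makes this non-zero. Thus (G3) fails locally only on countably many proper analytic sets.
\end{proof}

\section{Theta divisors of nodal curves}\label{sec:theta}

\subsection{The limit problem}
Let $\xi$ be simple. For $(\theta,t)\in\HH\times(\C^*)^P$, consider the following two problems for smooth $(1,0)$-forms on $X$:
\begin{align}
(\db+i\theta^{0,1})\eta&=0,&\eta(p)&=t_p\,\eta(\tau p)\quad(p\in P),&\eta|_{B_+}&=0,\label{eq:problem}\\
(\db-i\theta^{0,1})\eta^*&=0,&\eta^*(p)&=-t_p^{-1}\eta^*(\tau p)\quad(p\in P),&\eta^*|_{B_-}&=0.\label{eq:dual}
\end{align}
Let $X_\xi$ be the nodal curve obtained by identifying $p$ with $\tau p$ for each $p\in P$. Its arithmetic genus is $\gamma+|P|$. By \eqref{eq:count}, solutions of \eqref{eq:problem} are sections of a line bundle of degree $\gamma+|P|-1$ on $X_\xi$, and solutions of \eqref{eq:dual} are sections of its Serre dual. By Riemann--Roch the two spaces have equal dimension.

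The generalized Jacobian of $X_\xi$ is the semi-abelian variety
\[
J_\xi=\Pic^0(X_\xi)=\big(\HH\times(\C^*)^P\big)\Big/\big\{\big(\theta_G,(G(\tau p)/G(p))_{p\in P}\big)\ \big|\ G:X\to\mathbb S^1\text{ harmonic}\big\},
\]
an extension of $J$ by $(\C^*)^P$. It is also the quotient of its Lie algebra by the periods along loops in the smooth part of $X_\xi$; see \cite[Ch.~IIIb, \S5]{Mum84} and \cite[Ch.~V]{Ser88}. Define
\[
\iota:\HH\to J_\xi,\quad\iota(\theta)=[\theta,1],\qquad\mc F:=\{[\theta,t]\mid\eqref{eq:problem}\text{ has a non-zero solution}\}.
\]

We need an equation for $\mc F$. Fix a point $o\notin Z$. The spaces $H^0(X,K\otimes L_\theta(o))$ have dimension $\gamma$ and, after choosing a Poincar\'e bundle, form an algebraic vector bundle over $J$. Problem \eqref{eq:problem} imposes $\gamma$ linear conditions on them, one being the absence of a pole at $o$. So $\mc F$ is the zero set of a determinant, which in local trivializations has the form
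\begin{equation}\label{eq:theta}
\vartheta(\theta,t)=\sum_{S\subset P}\Delta_S(\theta)\prod_{p\in S}t_p.
\end{equation}
The coefficient $\Delta_S$ vanishes exactly when $K\otimes L_\theta$ has a non-zero section vanishing at the $\gamma-1$ points of $Z_S:=(P\setminus S)\cup\tau S\cup B_+$. Its zero set $\Theta_S\subset J$ is therefore the translate by $Z_S-K$ of the set of effective classes of degree $\gamma-1$. In particular $\Theta_S$ is a theta divisor of $X$: it is irreducible, and no non-zero translation preserves it.

\begin{lemma}\label{lemma:theta}
Let $\xi$ be generic.
\begin{enumerate}[label=\arabic*.]
\item $\mc F$ is an irreducible hypersurface, preserved by no non-zero translation of $J_\xi$. If $P\neq\emptyset$, then $\vartheta$ locally generates its ideal.
\item If $\pi:\mc G\to J_\xi$ is a surjective homomorphism of semi-abelian varieties, then $\pi^{-1}(\mc F)$ is irreducible.
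\item $\iota(\HH)$ is Zariski dense in $J_\xi$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Item 1.} If $P=\emptyset$, then $\mc F=\Theta_\emptyset$. Otherwise, the $\Theta_S$ are pairwise distinct by (G3), so the coefficients in \eqref{eq:theta} have no common factor. Suppose $\vartheta$ factors over the function field of $J$. Having degree one in each $t_p$, its two factors involve disjoint sets of variables. Picking $p$ from one set and $p'$ from the other, we get $\Delta_\emptyset\Delta_{\{p,p'\}}=\Delta_{\{p\}}\Delta_{\{p'\}}$. This is impossible, since the four zero sets are irreducible and distinct. By Gauss's lemma, $\vartheta$ is irreducible.

A translation preserving $\mc F$ multiplies $\vartheta$ by a unit, so it preserves each $\Theta_S$. Thus it has the form $[0,t^0]$. Comparing the constant and the linear terms of \eqref{eq:theta} gives $t^0=1$.
\medskip

\emph{Item 2.} Put $m=\dim\mc F=\gamma+|P|-1$. For $x_1,\dotsc,x_m\in X\setminus Z$, the divisor $B_++\sum x_i$ belongs to a section $\eta$ of some $K\otimes L_\theta$. Setting $t_p=\eta(p)/\eta(\tau p)$ defines a map $(X\setminus Z)^m\to\mc F$. It is a translate of the Abel map of $X_\xi$, so its image has dimension $m$ and is dense in $\mc F$. By the description of $J_\xi$ through periods, it induces a surjection onto $\pi_1(J_\xi)$.

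If $\pi$ is an isogeny, the induced covering of $(X\setminus Z)^m$ is therefore smooth and connected, and its image is dense in $\pi^{-1}(\mc F)$. A general $\pi$ is a quotient by a connected subgroup followed by an isogeny, and preimages under the former preserve irreducibility.
\medskip

\emph{Item 3.} The image of $\HH\times(\mathbb S^1)^P$ is a compact, Zariski dense subgroup of $J_\xi$. A character of it which is trivial on $\iota(\HH)$ is a monomial $\prod t_p^{n_p}$ with $\prod(G(\tau p)/G(p))^{n_p}=1$ for all harmonic $G$. By Abel's theorem $\sum n_p(\tau p-p)$ is principal, so all $n_p$ vanish by (G3). Hence $\iota(\HH)$ is dense in this subgroup.
\end{proof}

\subsection{Conormal directions}
Let $\Omega$ be the space of meromorphic $1$-forms on $X$ whose poles are simple and lie in $P\cup\tau P$, with opposite residues at $p$ and $\tau p$. If $\eta,\eta^*$ are non-zero solutions of \eqref{eq:problem} and \eqref{eq:dual}, then
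\[
\zeta:=\eta\eta^*/\omega\in\Omega\setminus0.
\]
We say that $\zeta$ is \emph{attached} to $[\theta,t]$. Write invariant vector fields on $J_\xi$ as $v=(\dot\theta,\dot s)$ with $\dot s_p=\dot t_p/t_p$, and put
\[
\langle\zeta,v\rangle:=\int_X\dot\theta\wedge\zeta-2\pi\sum_{p\in P}\dot s_p\Res_p\zeta.
\]
If $\zeta\in\Omega$ pairs to zero with every $v$, then it is holomorphic and orthogonal to itself, hence zero. We claim that if $\eta$ extends to a differentiable family of solutions along a curve with velocity $v$, then
\begin{equation}\label{eq:conormal}
\langle\zeta,v\rangle=0.
\end{equation}
Indeed, differentiating \eqref{eq:problem} shows that $d(\dot\eta\,\eta^*/\omega)=-i\dot\theta\wedge\zeta$ off $Z$. Stokes' theorem gives $\int_X\dot\theta\wedge\zeta=2\pi\sum_{x\in Z}\dot\eta(x)\eta^*(x)$. The points of $B_\pm$ contribute nothing to the sum, and the pair $p,\tau p$ contributes $\dot s_p\eta(p)\eta^*(p)$.

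\begin{lemma}\label{lemma:no-hyperplane}
Let $\xi$ be simple with a zero on $\partial M$, and let $a\in J_\xi$. Then the set $\{\theta\in\HH\mid a+\iota(\theta)\in\mc F\}$ contains no complex affine hyperplane.
\end{lemma}
\begin{proof}
Suppose it contains one. On an open subset of this hyperplane the solution spaces have constant dimension, so we can choose non-zero $\eta$ and $\eta^*$ holomorphically in $\theta$. By \eqref{eq:conormal}, $\zeta$ annihilates a fixed $(\gamma-1)$-dimensional space of vectors $v$. So $[\zeta]$ lies in a projective space of dimension at most $|P|$, and $|P|\leq\gamma-2$ by \eqref{eq:count}. The map $\theta\mapsto[\zeta]$ therefore has a fibre of positive dimension. On that fibre the divisor of $\eta$ is part of the fixed divisor of $\zeta\omega$, so it takes finitely many values. But this divisor determines $\theta$ modulo $\Gamma$, a contradiction.
\end{proof}

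\begin{lemma}\label{lemma:span}
Let $\xi$ be generic. Choose an attached form at each point of a Zariski dense subset of $\mc F$. Then these forms span $\Omega$.
\end{lemma}
\begin{proof}
A functional on $\Omega$ annihilating them can be written as $\langle\cdot,v\rangle$. On a Zariski open dense subset, $\mc F$ is smooth and the solution spaces have constant dimension. There, by \eqref{eq:conormal}, the tangent space of $\mc F$ is the kernel of $\langle\zeta,\cdot\rangle$ for any attached $\zeta$. Thus $v$ is tangent to $\mc F$ on a Zariski dense subset, and hence at all smooth points. Its flow consists of translations preserving $\mc F$, so $v=0$ by Lemma \ref{lemma:theta}.
\end{proof}

\subsection{Unicity}
We use the Ax--Schanuel theorem in the following form.

\begin{theorem}[Ax \cite{Ax72}; see also \cite{Kir09}]\label{thm:ax}
Let $\mc G$ be a complex semi-abelian variety, and let $Y$ be an irreducible analytic subset of its Lie algebra. If $\exp Y$ lies in no coset of a proper algebraic subgroup, then the Zariski closures satisfy
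\[
\dim\overline Y^{\,\mathrm{Zar}}+\dim\overline{\exp Y}^{\,\mathrm{Zar}}\geq\dim\mc G+\dim Y.
\]
\end{theorem}

Now take two admissible surfaces and identify their flux spaces by a real isomorphism $T$. An index $j$ marks the objects belonging to $M_j$.

\begin{prop}\label{prop:unicity}
Let $\xi$ be generic for both surfaces, and let $a_j\in J_{\xi,j}$. Suppose that $Y'\subset\HH$ is an irreducible analytic hypersurface, not an affine hyperplane, with $a_j+\iota_j(Y')\subset\mc F_j$ for $j=1,2$. Then:
\begin{enumerate}[label=\arabic*.]
\item $a_j+\iota_j(Y')$ is Zariski dense in $\mc F_j$;
\item there is a diffeomorphism $\psi:M_1\to M_2$ with $\psi^*g_2$ conformal to $g_1$ and $\psi^*T=\pm\mathrm{id}$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Item 1.} Let $\mc G\subset J_{\xi,1}\times J_{\xi,2}$ be the Zariski closure of the image of $\iota=(\iota_1,\iota_2)$. It is a semi-abelian variety whose Lie algebra contains $\HH$, and its projections $\pi_j$ are surjective by Lemma \ref{lemma:theta}. The preimage under $\iota$ of a coset of a proper algebraic subgroup is a countable union of proper affine subspaces, so it cannot contain $Y'$. By Theorem \ref{thm:ax}, the Zariski closure $\mc V$ of $\iota(Y')$ satisfies $\gamma+\dim\mc V\geq\dim\mc G+\gamma-1$. As $\mc V$ lies in the irreducible hypersurface $\pi_j^{-1}(\mc F_j-a_j)$, we obtain
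\begin{equation}\label{eq:V}
\pi_1^{-1}(\mc F_1-a_1)=\mc V=\pi_2^{-1}(\mc F_2-a_2).
\end{equation}
Applying $\pi_j$ proves the claim.
\medskip

\emph{Item 2.} By \eqref{eq:V} and Lemma \ref{lemma:theta}, the stabilizer of $\mc V$ equals both $\ker\pi_1$ and $\ker\pi_2$. These kernels intersect trivially, so both vanish. Hence $\pi_2\pi_1^{-1}$ is an isomorphism of algebraic groups, carrying $\mc F_1$ to a translate of $\mc F_2$. It is monomial on the tori, and on the abelian quotients it is the map $J_1\to J_2$ induced by $T$. Since the equation \eqref{eq:theta} is unique up to units, this map carries each $\Theta_{S,1}$ to a translate of some $\Theta_{S',2}$. So it is an isomorphism of principally polarized abelian varieties.

By Torelli's theorem \cite[Theorem 12.1]{Mil86}, such an isomorphism is induced up to sign by a biholomorphism $\Psi:X_1\to X_2$. That is, $\Psi^*(T\theta)^{0,1}=\pm\theta^{0,1}$, and for real $\theta$ conjugation gives $\Psi^*T\theta=\pm\theta$. The biholomorphism $\tau_2\Psi\tau_1$ satisfies the same identity. Automorphisms of a curve of genus at least two act faithfully on holomorphic forms, so $\tau_2\Psi\tau_1=\Psi$. Therefore one of $\Psi$ and $\tau_2\Psi$ maps $M_1$ onto $M_2$, and we take it as $\psi$.
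\end{proof}

\section{Large imaginary fluxes}\label{sec:large}

\subsection{The Bloch variety at infinity}\label{ssec:infinity}
Let $R_n\to\infty$ and $\phi_n\in\HH$ satisfy $R_n^{-1}\im\phi_n\to\xi$, with $\xi$ simple. The Hodge star maps $\HH_\R$ isomorphically onto $H^1(M,\partial M;\R)$. So we may write
\[
\phi_n=\beta_n+k_n+i\xi_n,\qquad k_n\in2\pi H^1(M;\Z),\quad *\xi_n\in2\pi H^1(M,\partial M;\Z),
\]
with $\beta_n\in\HH$ bounded. Put $\xi_n=R_n(\omega_n+\overline\omega_n)$, so that $\omega_n\to\omega$. By the integrality of $*\xi_n$, there is a smooth $e_n:X\to\mathbb S^1$ with
\[
e_n^{-1}de_n=R_n(\overline\omega_n-\omega_n),\qquad e_n|_{\partial M}=1,\qquad\tau^*e_n=e_n^{-1}.
\]
Near $x\in Z$ we use the coordinates of \S\ref{ssec:zeros} for $\omega_n$, chosen to converge to $z_x$. In them
\begin{equation}\label{eq:phase}
e_n^{-2}=\lambda_{x,n}\,e^{R_n(z^2-\bar z^2)},\qquad|\lambda_{x,n}|=1,
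\end{equation}
and $\lambda_{x,n}=1$ for $x\in\partial M$. Pass to a subsequence along which $\beta_n\to\beta$ and $\lambda_{x,n}\to\lambda_x$. So far only the conformal class of $g$ has been used. With $\alpha,\kappa$ from \eqref{eq:gauge}, set
\begin{equation}\label{eq:a}
a:=\big[\alpha+\beta,\,(-\lambda_pe^{-2\kappa(p)})_{p\in P}\big]\in J_\xi,\qquad Y:=\{\theta\in\HH\mid a+\iota(\theta)\in\mc F\}.
\end{equation}
Call $\theta$ \emph{exceptional} if $\alpha+\beta+\theta\in\Gamma$. Exceptional points form a discrete set.

\begin{prop}\label{prop:limit}
Let $\theta_n\to\theta$, where $\theta$ is not exceptional, and let $\sigma_n\in\C$ be bounded. Assume that $(\phi_n+\theta_n,\sigma_n)\in\mc B(g,A,q)$, and let $u_n$ be non-zero solutions at these points.
\begin{enumerate}[label=\arabic*.]
\item We have $\theta\in Y$.
\item Assume also that $\sigma_n=\mc O(R_n^{-1})$. Let $v_n$ be non-zero solutions at $(-\phi_n-\theta_n,\sigma_n)$ for a triple $(g',-A,q')$ with $g'$ conformal to $g$. After rescaling $u_n,v_n$ and passing to a subsequence, there is a form $\zeta$ attached to $a+\iota(\theta)$ such that
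\[
\int_Mu_nv_n\,V\to\pv\int_X\frac\zeta\omega\,V,\qquad\int_{\partial M}u_nv_n\,\rho\to4\,\pv\int_{\partial M}\frac\zeta\omega\,\rho
\]
for all smooth densities $V$ on $M$ and $\rho$ on $\partial M$.
\end{enumerate}
\end{prop}

The principal values are taken by removing the disks $|z_x|<r$ and letting $r\to0$.

\subsection{Oscillatory estimates}
Write $R=R_n$. All constants below are independent of $n$. Stationary phase gives
\begin{equation}\label{eq:stationary}
Re_n^{-2}\to\frac\pi2\sum_{x\in Z}\lambda_x\delta_x\qquad\text{weakly in }H^{-2}(X),
\end{equation}
where $\delta_x$ is the Dirac function in the coordinate $z_x$. To see this near $Z$, apply Plancherel's formula to \eqref{eq:phase}, recalling that $H^2$ functions have integrable Fourier transform. Away from $Z$, integrate by parts twice.

\begin{lemma}\label{lemma:oscillation}
For $s=9/20$ we have $\|e_n^{-2}h\|_{H^{-s}}\leq CR^{-2/5}\|h\|_{H^s}$.
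\end{lemma}
\begin{proof}
Let $F$ be a product of two functions of $H^1$-norm one. Then $F$ is bounded in $L^m$ for each $m<\infty$, and $\nabla F$ is bounded in $L^m$ for each $m<2$. Let $d$ be the distance to the zeros of $\omega_n$. Cut off at distance $R^{-1/2}$ and integrate by parts once in the outer region, where the gradient of the phase is comparable to $Rd$. By H\"older's inequality,
\[
\Big|\int_Xe_n^{-2}F\Big|\leq C\int_{d<2R^{-1/2}}|F|+\frac CR\int_{d>R^{-1/2}}\Big(\frac{|\nabla F|}d+\frac{|F|}{d^2}\Big)\leq C_\varepsilon R^{-1+\varepsilon}
\]
for every $\varepsilon>0$. So multiplication by $e_n^{-2}$ has norm $\mc O(R^{-8/9})$ from $H^1$ to $H^{-1}$. It has norm one on $L^2$, and we interpolate.
\end{proof}

Near a zero, solutions are modelled on the function
\[
E(z):=e^{z^2}\int_z^{\bar z}e^{-y^2}\,dy,\qquad\partial_{\bar z}E=e^{z^2-\bar z^2}.
\]
It is odd. It satisfies $|E(z)|\leq C(1+|z|)^{-1}$, since $e^{z^2}\int_z^{+\infty}e^{-y^2}dy$ obeys this bound for $\operatorname{Re}z\geq0$. In the product
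\begin{equation}\label{eq:model}
E(z)E(iz)=\int_z^{\bar z}e^{-y^2}\,dy\ \int_{iz}^{-i\bar z}e^{-y^2}\,dy,
\end{equation}
the first factor is odd and the second is even under $z\mapsto\bar z$. The first vanishes on the real axis and the second on the imaginary axis.

\subsection{Proof of Proposition \ref{prop:limit}}
We remove $k_n$ by a gauge transformation, which leaves $u_nv_n$ unchanged. Subsequences are taken without further mention.
\medskip

\emph{Step 1: a first order system.} Write $\partial_n,\db_n$ for $\partial_{\beta_n+\theta_n},\db_{\beta_n+\theta_n}$. Adding $i\xi_n$ to the flux replaces these operators by $e_n^{-1}\partial_ne_n$ and $e_n\db_ne_n^{-1}$. With $u_n=e_nU_n$, equation \eqref{eq:main} and the evenness of $u_n$ become
\begin{equation}\label{eq:system}
\db_nU_n=Re_n^{-2}w_n,\qquad\partial_nw_n=R^{-1}e_n^2W_{\sigma_n}U_n,\qquad\tau^*U_n=e_n^2U_n,
\end{equation}
where the first equation defines the $(0,1)$-form $w_n$.

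We have $\db_n=e^\kappa D_ne^{-\kappa}$, where $D_n=\db+i(\alpha+\beta_n+\theta_n)^{0,1}$ has smooth coefficients. Since $\theta$ is not exceptional, the limit of $D_n$ is injective on functions and surjective on $(1,0)$-forms. So $Q_n:=e^\kappa(D_n^*D_n)^{-1}D_n^*e^{-\kappa}$ is a left inverse of $\db_n$ on functions. Conjugating by $\tau$, we similarly get a right inverse $Q_n'$ of $\partial_n$ on $(0,1)$-forms. Both are uniformly bounded from $H^m$ to $H^{m+1}$ for $-2\leq m\leq1$. Define
\[
w_n^1:=Q_n'\partial_nw_n,\qquad w_n^0:=w_n-w_n^1,\qquad U_n^j:=Q_n(Re_n^{-2}w_n^j),\quad j=0,1.
\]
Then $U_n=U_n^0+U_n^1$ and $\partial_nw_n^0=0$.

Put $[U]:=\|U\|_{L^2(X)}+|\sigma_n|\|U\|_{L^2(\partial M)}$, and let $s=9/20$. As $1-s>1/2$, the trace theorem and its dual give $[U]\leq C\|U\|_{H^{1-s}}$ and $\|w_n^1\|_{H^s}\leq CR^{-1}[U_n]$. By Lemma \ref{lemma:oscillation},
\begin{equation}\label{eq:error}
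\|Re_n^{-2}w_n^1\|_{H^{-s}}+\|U_n^1\|_{H^{1-s}}\leq CR^{-2/5}[U_n]\leq C'R^{-2/5}[U_n^0],
\end{equation}
where the last step absorbs $[U_n^1]$ for large $n$. In particular $w_n^0\neq0$, and we normalize $\|w_n^0\|_{L^2}=1$. By ellipticity, $e^\kappa w_n^0$ converges in $C^\infty$. Thus $w_n^0\to w\neq0$ in $C^{1,1}$.
\medskip

\emph{Step 2: the main term.} By \eqref{eq:stationary}, $Re_n^{-2}w_n^0$ is bounded in $H^{-2}$. Hence $U_n^0$ is bounded in $H^{-1}$. The operator $1-\db_nQ_n$ is a smoothing projection conjugated by $e^\kappa$, so
\[
\db_nU_n^0=Re_n^{-2}w_n^0+\mc O_{L^\infty}(1).
\]
We subtract explicit approximate solutions of this equation. The remainders $c_n$ are locally bounded in $H^{-1}$, with $\db_nc_n$ locally bounded in $L^\infty$. By interior elliptic estimates they are locally bounded in $C^{1/2}$.

Away from $Z$ we subtract $-e_n^{-2}w_n^0/(2\overline\omega_n)$. Calling $f$ the limit of the remainders, we get
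\begin{equation}\label{eq:outer}
U_n^0-f-e_n^{-2}\widetilde f\to0\quad\text{locally uniformly on }X\setminus Z,\qquad\widetilde f:=-\frac w{2\overline\omega}.
\end{equation}

Near $x\in Z$, choose solutions of $\db_nh_n=0$ converging in $C^{1,1}$ to a nowhere vanishing function. Write $w_n^0=h_ny_n\,d\bar z$, and put
\[
\ell_n:=y_n(0)+\partial_zy_n(0)z,\qquad b_n:=-h_n\frac{y_n-\ell_n}{2\bar z},\qquad E_n(z):=\sqrt R\,E(\sqrt R\,z).
\]
The $b_n$ are uniformly Lipschitz because the $y_n$ are bounded in $C^{1,1}$. A direct computation gives $\db_n(\lambda_{x,n}h_n\ell_nE_n+e_n^{-2}b_n)=Re_n^{-2}w_n^0+\mc O_{L^\infty}(1)$. Therefore
\begin{equation}\label{eq:inner}
U_n^0=m_nE_n+e_n^{-2}b_n+c_n\quad\text{near }x,\qquad m_n,b_n,c_n\text{ bounded in }C^{1/2}.
\end{equation}
It follows that $U_n^0$ is bounded in $L^{3/2}(X)$, and that
\begin{equation}\label{eq:sizes}
\|U_n^0\|_{L^2(X)}\leq C\sqrt{\log R},\qquad\|U_n^0\|_{L^2(\partial M)}\leq CR^{1/4}.
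\end{equation}
So the right-hand side of \eqref{eq:error} is $\mc O(R^{-3/20})$. If $\sigma_n=\mc O(R^{-1})$, it is $\mc O(R^{-2/5}\sqrt{\log R})$.
\medskip

\emph{Step 3: proof of Item 1.} By Step 2 and the Riemann--Lebesgue lemma, $U_n\to f$ and $e_n^2U_n\to\widetilde f$ weakly in $L^{3/2}$. Passing to the limit in \eqref{eq:system}, using \eqref{eq:stationary} and \eqref{eq:error}, we find
\[
\db_{\beta+\theta}f=\frac\pi2\sum_{x\in Z}\lambda_xw(x)\,\delta_x\,d\bar z,\qquad\tau^*f=\widetilde f.
\]
So $e^{-\kappa}f$ is a meromorphic section of $L_{\alpha+\beta+\theta}$ with at most simple poles on $Z$, and $(f\omega)(x)=\lambda_xw(x)/2$. The second identity says that $\tau^*(f\omega)=-w/2$, which is not identically zero. With \eqref{eq:coordinates} we obtain
\begin{equation}\label{eq:matching}
(f\omega)(x)=-\epsilon_x\lambda_x\,(f\omega)(\tau x),\qquad x\in Z.
\end{equation}
As $\kappa$ is odd, $\eta:=e^{-\kappa}f\omega$ is a non-zero solution of \eqref{eq:problem} at $a+\iota(\theta)$.
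\medskip

\emph{Step 4: proof of Item 2.} Apply Steps 1--3 to $v_n=e_n^{-1}U_n^*$. This replaces $\kappa,\omega,\lambda_x$ by $-\kappa,-\omega,\lambda_x^{-1}$. The adapted coordinates become $iz_x$ for $x\in M$ and $-iz_x$ for $x\in\tau P$, and $B_+$ and $B_-$ are exchanged. We obtain limits $f^*$ and $\widetilde f^*=\tau^*f^*$. Rewritten in the original coordinates, \eqref{eq:matching} says that $\eta^*:=e^\kappa f^*\omega\neq0$ solves \eqref{eq:dual} at $a+\iota(\theta)$. For the attached form $\zeta=\eta\eta^*/\omega$ we have $ff^*=\zeta/\omega$. The analogue of \eqref{eq:inner} involves $E_n^*(z):=E_n(iz)$.

Now $u_nv_n=U_nU_n^*$. By \eqref{eq:error} and \eqref{eq:sizes}, this product differs from $U_n^0U_n^{*0}$ by a term tending to zero in $L^1(X)$ and in $L^1(\partial M)$.

We claim that the disks $|z|<r$ contribute $\mc O(r^{1/2})$ to both integrals, uniformly in $n$. Expand the product by \eqref{eq:inner}. In the area integral all terms are $\mc O(|z|^{-1})$, except for $E_nE_n^*$ times a coefficient bounded in $C^{1/2}$. By \eqref{eq:model}, $E_nE_n^*$ has integral zero over the disk. So we may subtract the value of the coefficient at $0$, which leaves $\mc O(|z|^{-3/2})$. In the boundary integral, $\partial M$ is one of the two coordinate axes, and on it $e_n=1$ and $E_nE_n^*=0$. The remaining unbounded terms are the odd functions $E_n,E_n^*$ times coefficients bounded in $C^{1/2}$. The same subtraction leaves $\mc O(|z|^{-1/2})$, and the claim follows.

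Outside the disks we use \eqref{eq:outer}. On $X$ the product converges weakly to $ff^*+\tau^*(ff^*)$. On $\partial M$ we have $e_n=1$, $\widetilde f=f$ and $\widetilde f^*=f^*$, so it converges to $4ff^*$. Since $\int_Mu_nv_nV=\frac12\int_Xu_nv_nV$, letting $r\to0$ gives both formulas.\qed

\begin{cor}\label{cor:proper}
For each $\sigma\in\C$, the slice $\{\theta\mid(\theta,\sigma)\in\mc B(g,A,q)\}$ is a proper subset of $\HH$. Moreover, $\Lambda_{g,A+i\theta,q}$ is defined for an open dense set of $\theta\in\HH_\R$.
\end{cor}
\begin{proof}
A non-zero $\xi$ with integral zero over a boundary circle changes sign along that circle, and changing sign is an open condition. So there is a simple $\xi$ with a zero on $\partial M$. Take $\phi_n=in\xi$. If a slice were all of $\HH$, Proposition \ref{prop:limit} would give $Y=\HH$, contradicting Lemma \ref{lemma:no-hyperplane}.

Solutions with zero Dirichlet data extend to odd solutions of \eqref{eq:main} with $\sigma=0$. Steps 1--3 apply to them, with the opposite sign in \eqref{eq:matching}. This leads to \eqref{eq:problem} with $-t$ and $B_-$ in place of $t$ and $B_+$, for which the proof of Lemma \ref{lemma:no-hyperplane} is unchanged. So the fluxes admitting such a solution form a proper analytic subset of $\HH$.
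\end{proof}

\section{Unique determination}\label{sec:unique}

\subsection{One component at infinity}\label{ssec:component}
Recall that closed sets $C_n$ \emph{converge} to $C$ if every point of $C$ is a limit of points of $C_n$, and every cluster point of such a sequence lies in $C$. Every sequence of closed subsets of a Euclidean space has a convergent subsequence.

By Corollary \ref{cor:proper}, $\mc B(g,A,q)$ is a hypersurface. Fix an irreducible component $\mc C$ and a number $\sigma_0$ for which $\mc C_0:=\{\theta\mid(\theta,\sigma_0)\in\mc C\}$ is non-empty. By the same corollary, $\mc C_0$ is a hypersurface in $\HH$. Let $\mc A\subset\HH_\R$ be the closure of $\im\mc C_0$, and choose $R_n\to\infty$ so that $R_n^{-1}\mc A$ converges to a closed set $\Sigma$. Then $0\in\Sigma$, and each $\xi\in\Sigma$ is the limit of $R_n^{-1}\im\phi_n$ for some $\phi_n\in\mc C_0$.

\begin{lemma}\label{lemma:component}
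Let $\phi_n\in\mc C_0$ and $R_n^{-1}\im\phi_n\to\xi$, where $\xi$ is simple and has a zero on $\partial M$. Along a subsequence, the set $Y$ of \eqref{eq:a} has an irreducible component $Y'\ni0$ with the following property. For each $\theta\in Y'$ and each bounded sequence $\sigma_n$, there are $\theta_n\to\theta$ with $(\phi_n+\theta_n,\sigma_n)\in\mc C$ for large $n$. Moreover, $Y'$ is a hypersurface and is not a hyperplane.
\end{lemma}
\begin{proof}
The last sentence follows from Lemma \ref{lemma:no-hyperplane}. Let $\widehat Y$ be the union of $Y$ and the exceptional points, a proper analytic subset of $\HH$. We may assume that $C_n:=\mc C-(\phi_n,0)$ converges to a set $C$. It contains $(0,\sigma_0)$, and $C\subset\widehat Y\times\C$ by Proposition \ref{prop:limit}.

Let $(\theta,\sigma)\in C$. In suitable affine coordinates there are arbitrarily small polydisks $D\times D'\subset\C\times\C^{\gamma-1}$ around $\theta$ such that $\partial D\times\overline{D'}$ misses $\widehat Y$. Let $D''\subset\C$ be any disk containing $\sigma$. For large $n$, the hypersurface $C_n$ meets $D\times D'\times D''$ and misses $\partial D\times\overline{D'}\times\overline{D''}$. Its part in this polydisk thus projects properly to $D'\times D''$, and hence onto it.

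It follows that $C=C'\times\C$ for a closed set $C'\subset\widehat Y$, whose points have the required approximation property. It also follows that $C'\cap(D\times D')$ projects onto $D'$. Consequently the smooth points of $Y$ lying in $C'$ are dense in $C'$, and they form an open subset of $Y$. So $C'$ is a union of irreducible components of $Y$, and we choose one through $0$.
\end{proof}

The next lemma is where the bound $\gamma\geq5$ is needed.

\begin{lemma}\label{lemma:directions}
Let $O\subset M\setminus\partial M$ be open and non-empty. Then $\Sigma$ contains a non-empty open subset of $\HH_\R$, all of whose elements are simple and have a zero in $O$ and a zero on $\partial M$.
\end{lemma}
\begin{proof}
\emph{Step 1: the components of $\HH_\R\setminus\Sigma$ are convex.} Let $F$ be an entire function with zero set $\mc C_0$. By Bochner's tube theorem \cite[Theorem 2.5.10]{Hor90}, a holomorphic function on the tube over a connected open set extends to the tube over its convex hull. Applied to $1/F$, this shows that the components of $\HH_\R\setminus\mc A$ are convex. A path avoiding $\Sigma$ has a connected neighbourhood avoiding $R_n^{-1}\mc A$ for all large $n$. The convex hull of this neighbourhood then avoids these sets as well, and so it avoids $\Sigma$.
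\medskip

\emph{Step 2: a simple $\xi\in\Sigma$ with a zero on $\partial M$ is an interior point of $\Sigma$.} Otherwise, take $\xi'\notin\Sigma$ very close to $\xi$, and let $y_n\in\mc A$ be a nearest point to $R_n\xi'$. Then $|R_n\xi'-y_n|\to\infty$. Along a subsequence, the direction of $R_n\xi'-y_n$ converges to a unit vector $\mathbf n$, and $y_n/R_n\to\xi''$ with $|\xi''-\xi'|\leq|\xi-\xi'|$. So $\xi''$ is again simple with a zero on $\partial M$.

Choose $\phi_n\in\mc C_0$ with $\im\phi_n-y_n\to0$, and apply Lemma \ref{lemma:component}. The open balls centred at $R_n\xi'$ with $y_n$ on their boundary avoid $\mc A$. In the limit this gives $\im(\mathbf n\cdot\theta)\leq0$ on $Y'$, with equality at $0$. By the maximum principle $Y'$ is the hyperplane $\mathbf n\cdot\theta=0$, a contradiction.
\medskip

\emph{Step 3: conclusion.} Fix $p\in O$ and a boundary circle $N$. The conditions $\omega(p)=0$ and $\int_N\xi=0$ define a subspace of $\HH_\R$ of dimension at least $\gamma-3\geq2$. Its unit sphere is connected and has $0\in\Sigma$ in its convex hull. By Step 1, this sphere contains a point $\xi_0\in\Sigma$. All elements of a small open ball $\mathbb B\subset\HH_\R$ around $\xi_0$ change sign on $N$ and have a zero in $O$. By Step 2, it remains to find a simple element of $\Sigma\cap\mathbb B$.

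Suppose there is none. The non-simple forms make up a proper real algebraic set. So $\mathbb B\setminus\Sigma$ is dense in $\mathbb B$ and has finitely many components, all convex. There are at least two, since an open dense convex subset of $\mathbb B$ would contain $\xi_0$. Separate the components pairwise by hyperplanes. By density, each component is then the intersection of $\mathbb B$ with the corresponding open half-spaces. Hence $\Sigma\cap\mathbb B$ contains an open piece of a hyperplane.

Complexifying, we get a hyperplane in $H^0(X,K)$ all of whose elements have a multiple zero; it passes through $0$, as this property is invariant under scaling. But $K$ is very ample, so the base divisor of such a linear system has degree at most one. By Bertini's theorem its general element has simple zeros, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thmc}}\label{ssec:proofC}
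Let $\mc C$ be the common component, and define $\Sigma$ as in \S\ref{ssec:component}.
\medskip

\emph{Step 1: the conformal class.} By Lemmas \ref{lemma:generic} and \ref{lemma:directions}, there is $\xi\in\Sigma$ which is generic for both surfaces and has a zero on $\partial M_1$. Let $\phi_n$ and $Y'$ be as in Lemma \ref{lemma:component} for the first triple. Along a further subsequence, \eqref{eq:a} defines points $a_1,a_2$ for the two triples. Proposition \ref{prop:limit} gives $a_j+\iota_j(\theta)\in\mc F_j$ for all non-exceptional $\theta\in Y'$, and so for all $\theta\in Y'$. Proposition \ref{prop:unicity} now provides a conformal diffeomorphism $\psi$ with $\psi^*T=\pm\mathrm{id}$.

Replace the second triple by $(\psi^*g_2,\pm\psi^*A_2,\psi^*q_2)$. By \eqref{eq:transpose} we are reduced to the case where $M_1=M_2=M$, the metrics are conformal, and $T=\mathrm{id}$.
\medskip

\emph{Step 2: the magnetic potential.} Let $O$ be as in Lemma \ref{lemma:directions}, let $\mc U\subset\Sigma$ be the open set it provides, and take a generic $\xi\in\mc U$. Repeat the construction of Step 1. The objects $\beta$, $\lambda_x$, $\iota$ and $\mc F$ are now the same for both triples. By Proposition \ref{prop:unicity}, both $\mc F-a_1$ and $\mc F-a_2$ equal the Zariski closure of $\iota(Y')$. So $a_1=a_2=:a$ by Lemma \ref{lemma:theta}. In view of \eqref{eq:a}, there is a harmonic $G:X\to\mathbb S^1$ with
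\[
\alpha_1-\alpha_2=\theta_G,\qquad e^{2(\kappa_2-\kappa_1)(p)}=G(\tau p)/G(p),\quad p\in P.
\]
Taking absolute values shows that $\kappa_1=\kappa_2$ on $P$, and so at a point of $O$. As $O$ is arbitrary, $\kappa_1=\kappa_2$. The imaginary forms $i(\alpha_1-\alpha_2)$ and $G^{-1}dG$ have the same $(0,1)$-part, so they are equal. Thus $A_1-A_2=G^{-1}dG$, and after a gauge transformation we may assume that $A_1=A_2=A$.
\medskip

\emph{Step 3: the electric potential.} Put $V:=\mu_1-\mu_2$ and $\rho:=ds_1-ds_2$. At $(\theta,\sigma)\in\mc C$ there is a non-zero solution $u$ for $(g_1,A,q_1)$. By \eqref{eq:transpose}, there is also a non-zero solution $v$ at $(-\theta,\sigma)$ for $(g_2,-A,q_2)$. Subtracting the two forms \eqref{eq:form} gives
\begin{equation}\label{eq:identity}
\int_Muv\,V=\sigma\int_{\partial M}uv\,\rho.
\end{equation}
Keep $\mc U$, $\xi$ and $Y'$ from Step 2. For non-exceptional $\theta\in Y'$, apply \eqref{eq:identity} at the points given by Lemma \ref{lemma:component} with $\sigma_n=0$. Proposition \ref{prop:limit} yields
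\begin{equation}\label{eq:vanishing}
\pv\int_X\frac\zeta\omega\,V=0
\end{equation}
for a form $\zeta$ attached to $a+\iota(\theta)$. These points are Zariski dense in $\mc F$, so by Lemma \ref{lemma:span}, \eqref{eq:vanishing} holds for all $\zeta\in\Omega$.

In particular $\int_X(\eta/\omega)V=0$ for holomorphic $\eta$. This holds for every generic $\xi\in\mc U$, and by continuity on all of $\mc U$. We differentiate it along $\omega+s\eta'$, with $\eta'$ real. The zero at $x$ moves with velocity $-\eta'(x)$. The derivatives of $(z-z_0)^{-1}$ with respect to $z_0$ and $\bar z_0$ are $\mathrm{p.v.}\,(z-z_0)^{-2}$ and $-\pi\delta_{z_0}$, and these may be tested against the Lipschitz density $V$. Also, $\overline{\eta'(x)}=\epsilon_x\eta'(\tau x)$. Writing $V(x)=V(\tau x)$ for the value of $V$ at $x$ in the coordinate $z_x$, we obtain
\begin{equation}\label{eq:local}
\pv\int_X\frac{\eta\eta'}{\omega^2}\,V=\pi\sum_{x\in Z}\epsilon_xV(x)\,\eta(x)\,\eta'(\tau x).
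\end{equation}
Both sides are complex linear in $\eta'$, so \eqref{eq:local} holds for all holomorphic $\eta,\eta'$.

Return to a generic $\xi\in\mc U$, and let $p\in P$. Since $\tau$ fixes at least two points of $Z$, there is a partition $Z=\{p,\tau p\}\sqcup Z'\sqcup Z''$ in which $Z'$ and $Z''$ are $\tau$-invariant and have $\gamma-2$ elements each. Take $\eta,\eta'$ as in \eqref{eq:two-points}. Then $\eta\eta'/\omega\in\Omega$, so \eqref{eq:vanishing}, \eqref{eq:local} and \eqref{eq:two-points} give
\[
0=V(p)\big(\eta(p)\eta'(\tau p)+\eta(\tau p)\eta'(p)\big)=V(p)\,\frac{\eta'(p)}{\eta(\tau p)}\,\big(\eta(\tau p)^2-\eta(p)^2\big).
\]
By (G1) and (G2), $V(p)=0$. As $P$ meets the arbitrary open set $O$, we conclude that $V=0$. If $g_2=cg_1$, this says $cq_2=q_1$.
\medskip

\emph{Step 4: the boundary metric.} Since $V=0$, we may repeat the first part of Step 3 with $\sigma_n=R_n^{-1}$, dividing \eqref{eq:identity} by $\sigma_n$. This gives
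\begin{equation}\label{eq:boundary}
\pv\int_{\partial M}\frac\eta\omega\,\rho=0,\qquad\eta\in H^0(X,K),\quad\xi\in\mc U.
\end{equation}
For a meromorphic function $\Phi$ on $X$, let $I(\Phi)$ be the mean of its distributional boundary values from the two sides of $\partial M$, tested against $\rho$. This is the principal value when the poles on $\partial M$ are simple. The linear functional $I$ commutes with differentiation in a parameter which moves these poles along $\partial M$. Differentiating \eqref{eq:boundary} repeatedly in real directions, and using multilinearity, we get
\[
I(\eta_1\dotsm\eta_m/\omega^m)=0,\qquad m\geq1,\quad\eta_1,\dotsc,\eta_m\in H^0(X,K).
\]
Since $X$ is not hyperelliptic, these products span $H^0(X,K^m)$ by Max Noether's theorem \cite[Ch.~III, \S2]{ACGH85}. Fix $\xi\in\mc U$ and $p\in P$. It follows that $\int_{\partial M}\Phi\rho=0$ for every meromorphic $\Phi$ with poles only at $p$ and $\tau p$.

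Each component of $X\setminus\partial M$ contains one of these two points. By Runge's theorem on compact Riemann surfaces \cite{Roy67}, such $\Phi$ approximate uniformly on $\partial M$ every function holomorphic near $\partial M$. They are therefore dense in $C(\partial M)$, and $\rho=0$. Hence $c=1$ on $\partial M$, which finishes the proof of \eqref{eq:equivalence}.\qed

\subsection{Band functions and flat connections}\label{ssec:proofAB}

\begin{proof}[Proof of Theorem \ref{thma}]
In the given open set, pick a flux at which the multiplicity of $\sigma_k(g_1,A_1,q_1;\theta)$ is minimal. Nearby the multiplicity is constant. The DN map depends analytically on $\theta$, so this band function is real-analytic there and extends holomorphically to an open subset of $\HH$. The real part of its graph lies in both Bloch varieties. As these are analytic sets, so does the complex graph near the chosen point. By Corollary \ref{cor:proper} the two varieties are hypersurfaces, so they share an irreducible component, and Theorem \ref{thmc} applies.
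\end{proof}

\begin{proof}[Proof of Theorem \ref{thmb}]
We first note that on a surface with $\chi<0$, a conformal automorphism $\varphi$ acting trivially on $H^1(\,\cdot\,;\R)$ is the identity. Indeed, extend $\varphi$ to the double, which has genus at least two. One of $\varphi$ and $\tau\varphi$ is holomorphic and fixes all holomorphic forms, so it is the identity. It cannot be $\tau\varphi$, which exchanges the two halves.

Let $h\in H^1(M;\Z/4)$ have order four, and let $\widetilde M\to M$ be the associated connected cyclic cover, with deck generator $\varphi$. Then $b_1(\widetilde M)=1-4\chi(M)\geq5$. For any lifted metric, $\varphi$ and $\varphi^2$ act holomorphically and freely on the double of $\widetilde M$. If this double were hyperelliptic, $\varphi$ would descend to a M\"obius transformation, and $\varphi^2$ would fix the points lying over one of its fixed points. So $\widetilde M$ is admissible for both lifted metrics.

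The direct image of a flat unitary line bundle on $\widetilde M$ is a flat unitary bundle of rank four on $M$. It is trivial as a Hermitian bundle, because $M$ retracts onto a graph. The corresponding DN maps on $\widetilde M$ and on $M$ are unitarily equivalent. By Corollary \ref{cor:proper}, Theorem \ref{thma} therefore applies to the lifted triples, with $T=\mathrm{id}$. It gives a diffeomorphism $\widetilde\psi$ acting by $\pm\mathrm{id}$ on $H^1(\widetilde M;\R)$.

By the first paragraph, $\widetilde\psi^{-1}\varphi^{-1}\widetilde\psi\varphi$ is the identity. So $\widetilde\psi$ descends to a diffeomorphism $\psi$ of $M$ with $\psi^*h=h$. It acts by the same sign on $H^1(M;\R)$, and hence on $H^1(M;\Z/4)$, since $H_1(M;\Z)$ is free. As $h\neq-h$, the sign is $+$. The statements about $g$ and $q$ in \eqref{eq:equivalence} follow. Moreover, $\psi^*A_2-A_1$ is closed, and its holonomy is a power of the character $i^h$.

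By the first paragraph again, $\psi$ does not depend on $h$. Since $b_1(M)\geq2$, we can choose two classes $h$ generating subgroups with trivial intersection. The holonomy of $\psi^*A_2-A_1$ is then trivial, that is, $\psi^*A_2-A_1=G^{-1}dG$ for some $G:M\to\mathbb S^1$.
\end{proof}

\end{document}
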